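\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\og}{\overline g}
\newcommand{\ug}{\underline g}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{prevtheorem}{Theorem}
\renewcommand{\theprevtheorem}{\Alph{prevtheorem}}

\begin{document}

\title[Random matching on rectifiable sets]{Asymptotics for Random Euclidean Matching Problems on Rectifiable Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bipartite matching, Empirical measure, Wasserstein distance, Rectifiable sets, Hausdorff measure, Monge--Amp\`ere equation}
\subjclass{Primary 60D05, 49Q22, 28A78; Secondary 60F25, 35J96}

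\begin{abstract}
Two independent samples of size $N$ are drawn from an arbitrary probability measure on a compact $d$-rectifiable set and are matched optimally for the cost $|x-y|^p$. We prove that for $0<p<d/2$ the expected cost, divided by $N^{1-p/d}$, converges to a universal multiple of $\int\rho^{1-p/d}\,d\mc H_d$, where $\rho$ is the density of the measure. In $\RR^d$ this closes the gap between the upper and lower bounds of Barthe and Bordenave. We obtain the same formula in the critical case $d=2$, $p=1$, with the normalization $\sqrt{N\log N}$ and with a constant given by a radial Monge--Amp\`ere equation. Both results also hold for the cost of transporting one sample to its law.
\end{abstract}

\maketitle

\section{Introduction.}

The cheapest way of pairing $N$ random red points with $N$ random blue points is a basic object of probabilistic combinatorial optimization. Its cost also measures how fast an empirical measure approaches its source. For one-colour problems, such as the travelling salesman problem, the exact growth of the cost for a general distribution goes back to \cite{BHH}. With two colours, a local excess of one colour must be carried elsewhere, and exact asymptotics are much harder to obtain.

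Fix $p>0$. For finite measures $\alpha,\beta$ of equal mass, let $W(\alpha,\beta)$ be the minimum of $\int|x-y|^p\,d\gamma$ over all measures $\gamma$ with marginals $\alpha$ and $\beta$. Let $\mu$ be a probability measure on a compact set $A\subset\RR^{d'}$, and let $X_1,Y_1,X_2,Y_2,\dots$ be independent points with law $\mu$. The {\em one-sample} and {\em two-sample costs} are
\begin{align*}
\mc C_1(\mu,N)&:=\EE\,W\Big(\sum_{i=1}^N\delta_{X_i},N\mu\Big),\\
\mc C_2(\mu,N)&:=\EE\,W\Big(\sum_{i=1}^N\delta_{X_i},\sum_{i=1}^N\delta_{Y_i}\Big)
=\EE\min_{\sigma}\sum_{i=1}^N|X_i-Y_{\sigma(i)}|^p,
\end{align*}
where $\sigma$ runs over all permutations. We treat the two together, and $m\in\{1,2\}$ always denotes the number of samples. We address three questions.

\medskip
(i) Does the normalized cost converge when $\mu$ is not uniform?

(ii) Does it converge, and to what, in the planar case $p=1$, where all length scales contribute?

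(iii) How does the answer depend on $A$ when $A$ has no smoothness?
\medskip

Our plan is borrowed from the work of Borodachov, Hardin and Saff \cite{BHS} on hypersingular Riesz energy. They prove one additivity inequality for the upper limit of the normalized energy and an opposite one for the lower limit. They then cut a rectifiable set into almost isometric copies of flat sets, freeze the weight on small pieces, and discard the remainder by a regularity lemma. Here the density of $\mu$ takes the place of the weight.

The obstacle is that the matching cost is not of short range, so it satisfies only one of the two inequalities. The other holds for a truncated cost, in which a point may stay unmatched for a small fee. Most of our work goes into showing that the two costs agree asymptotically on a cube.

The rest of this section fixes notation and recalls earlier work. The results are stated in Section 2. Section 3 contains the basic lemmas, Section 4 reduces everything to the cube, and Sections 5 and 6 deal with the cube.

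\subsection{Notation and previous results.}

We write $\mc L_d$ for Lebesgue measure, $\mc H_d$ for Hausdorff measure normalized to agree with $\mc L_d$ on $\RR^d$, and $|\nu|$ for the total variation of a measure $\nu$. We put $\square:=[0,1]^d$ and $\mc L^\square:=\mc L_d|_\square$. A set is {\em $d$-rectifiable} if it is a Lipschitz image of a bounded subset of $\RR^d$. The {\em density} $\rho$ of a measure $\mu$ on such a set is defined by the Lebesgue decomposition $\mu=\rho\,\mc H_d+\mu_s$.

The basic result on question (i) is due to Barthe and Bordenave \cite{BB}. Its one-sample analogue is due to Dereich, Scheutzow and Schottstedt \cite{DSS}.

\begin{prevtheorem}\label{thmA}
Let $0<p<d/2$. There are constants $0<C'\le C''<\infty$ such that, for every compactly supported probability measure $\mu$ on $\RR^d$,
$$
C'\int\rho^{1-p/d}\le\liminf_{N\to\infty}\frac{\mc C_2(\mu,N)}{N^{1-p/d}}
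\le\limsup_{N\to\infty}\frac{\mc C_2(\mu,N)}{N^{1-p/d}}\le C''\int\rho^{1-p/d}.
$$
For $\mu=\mc L^\square$ the limit exists and equals $C''$.
\end{prevtheorem}

The constant $C'$ comes from a variant of the problem in which points may be sent to the boundary of the cube. Whether $C'=C''$ was left open in \cite{BB}, and the existence of the limit for non-uniform densities is listed as an open problem in \cite{GT2}. For $p=1$ the limit formula was asserted in \cite{DY}, but \cite{BB} points out a gap in the proof of the lower bound. For the uniform measure on a cube, see also \cite{BM}, and \cite{GT1} for all $p\ge1$ and $d\ge3$. The closest result we know for non-uniform measures is that of Huesmann, Goldman and Trevisan \cite{HGT}. They obtain the limit in the one-sample problem with $p=2$, for regular densities in $\RR^d$.

For question (ii), the order of growth was found by Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. The upper bound was extended to general measures by Talagrand \cite{T1}; see also \cite{BL}.

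\begin{prevtheorem}\label{thmB}
Let $d=2$ and $p=1$. For $N\ge2$ we have $\mc C_2(\mu,N)\le C\sqrt{N\log N}$ for every probability measure $\mu$ on $\square$, and $\mc C_2(\mc L^\square,N)\ge C^{-1}\sqrt{N\log N}$.
\end{prevtheorem}

Talagrand \cite{T2} asked whether the ratio converges for the uniform measure on the square. For $p=d=2$ the corresponding limit was predicted in \cite{CLPS} and established in \cite{AST,AGT}.

We also recall a recent announcement, by S.~Feng and G.~Mordant if our memory is right, of the limit for the uniform measure on the flat two-dimensional torus and all $p\ge1$, by way of a martingale problem and a parabolic Monge--Amp\`ere equation. We have not been able to check this reference and we use no result from it. We claim no priority for the uniform periodic case, or for the appearance of that equation.

\section{Main results.}

Our first theorem answers questions (i) and (iii). No assumption is made on the measure.

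\begin{theorem}\label{th1}
Let $0<p<d/2$ and $m\in\{1,2\}$. There is a constant $C_{p,d,m}\in(0,\infty)$ such that, for every compact $d$-rectifiable set $A\subset\RR^{d'}$ and every Borel probability measure $\mu$ on $A$,
$$
\lim_{N\to\infty}\frac{\mc C_m(\mu,N)}{N^{1-p/d}}=C_{p,d,m}\int_A\rho^{1-p/d}\,d\mc H_d .
$$
\end{theorem}

To state the planar result, let $y$ be the solution of
\begin{equation}\label{ode}
y(0)=1,\qquad y'(s)=-\frac12\Big(\frac1s\int_0^s\frac{dt}{y(t)^2}\Big)^{1/2}.
\end{equation}
Let $s_0$ be the point where $y$ reaches zero, and put $\kappa:=s_0^{-1/2}$. As shown in Section 6, $\kappa=u(0)$ for a radial concave function $u$ on the unit disc with
$$
\det D^2u=u^{-2}\ \text{ in the disc},\qquad u=0\ \text{ on the circle}.
$$

\begin{theorem}\label{th2}
Let $p=1$ and $m\in\{1,2\}$. For every compact $2$-rectifiable set $A\subset\RR^{d'}$ and every Borel probability measure $\mu$ on $A$,
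$$
\lim_{N\to\infty}\frac{\mc C_m(\mu,N)}{\sqrt{N\log N}}=C_{1,2,m}\int_A\sqrt\rho\,d\mc H_2,
\qquad C_{1,2,m}:=\kappa\sqrt{\frac m{4\pi}} .
$$
\end{theorem}

{\bf Remarks.} A rough evaluation of the power series of $y$ gives $\kappa\approx0.85$; this value is not used. The range of $p$ in Theorem \ref{th1} cannot be enlarged when $d\ge3$. Indeed, if $\mu$ is uniform on two unit cubes at distance $D$, then $\mc C_m(\mu,N)\ge cD^p\sqrt N$. We do not treat the other critical case, $d=1$ and $p=1/2$.

Taking $A$ to be a cube we obtain the following.

\begin{corollary}
The limit in Theorem \ref{thmA} exists for every $\mu$, and one may take $C'=C''$. For $p=1$ and the uniform measure on the unit square,
$$\mc C_2(\mc L^\square,N)\big/\sqrt{N\log N}\to\kappa/\sqrt{2\pi}.$$
\end{corollary}

H\"older's inequality identifies the measure that is hardest to match.

\begin{corollary}
If $\mc H_d(A)>0$, the limits in Theorems \ref{th1} and \ref{th2} are at most $C_{p,d,m}\mc H_d(A)^{p/d}$. Equality holds only for $\mu=\mc H_d|_A/\mc H_d(A)$.
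\end{corollary}

Both theorems rest on a statement about truncated costs. For finite measures $\alpha,\beta$ of possibly different masses and $\lambda>0$, let
$$
T_\lambda(\alpha,\beta):=\min_\gamma\Big\{\int|x-y|^p\,d\gamma+\lambda\big(|\alpha|+|\beta|-2|\gamma|\big)\Big\}.
$$
The minimum is over {\em partial plans}, that is, measures $\gamma\ge0$ whose marginals are at most $\alpha$ and $\beta$. Given a measure $\nu$, let $\sX_\nu$ be a Poisson process with intensity $\nu$. Let $\sY_\nu:=\nu$ if $m=1$, and let $\sY_\nu$ be an independent copy of $\sX_\nu$ if $m=2$. Put
$$\mc E_\lambda(\nu):=\EE\,T_\lambda(\sX_\nu,\sY_\nu).$$

From now on we are either in the {\em subcritical case} $0<p<d/2$ or in the {\em critical case} $p=1$, $d=2$. We set $a:=p/d$ and, for real $N\ge2$,
$$
(\tau(N),\lambda_N):=\begin{cases}(N^{1-a},\,N^{-a}),&\text{subcritical case},\\
(\sqrt{N\log N},\,(\log N)^{-1/8}),&\text{critical case}.\end{cases}
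$$
For a finite measure $\nu$ with compact support, and $\Lambda>0$, define
$$
\og(\nu):=\limsup_{N\to\infty}\frac{\mc E_\lambda(N\nu)}{\tau(N)},\qquad
\ug_\Lambda(\nu):=\liminf_{N\to\infty}\frac{\mc E_{\Lambda\lambda_N}(N\nu)}{\tau(N)},
$$
and $\ug(\nu):=\sup_\Lambda\ug_\Lambda(\nu)$. In the definition of $\og$, $\lambda$ is any fixed positive number with $\lambda\ge(\operatorname{diam}\operatorname{supp}\nu)^p$. We shall see that its choice is irrelevant. Clearly $\ug\le\og$.

\begin{theorem}\label{th3}
{\rm(a)} In the subcritical case, $\ug(\mc L^\square)=\og(\mc L^\square)$. The common value, denoted by $C_{p,d,m}$, is positive and finite.

{\rm(b)} In the critical case, $\ug_\Lambda(\mc L^\square)=\og(\mc L^\square)=\kappa\sqrt{m/(4\pi)}$ for every $\Lambda>0$.
\end{theorem}

\section{Lemmas.}

Unless stated otherwise, constants $C$ depend only on $p$ and $d$.

\subsection{Divide and conquer.}

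We begin with some properties of $T_\lambda$. It is nondecreasing in $\lambda$. It is positively homogeneous and subadditive in the pair $(\alpha,\beta)$, and hence convex. Pairs with $|x-y|^p\ge2\lambda$ can be deleted from a plan at no loss. So $T_\lambda$ is additive over pairs of measures whose supports are that far apart. Next,
\begin{align}
|T_\lambda(\alpha,\beta)-T_\lambda(\alpha',\beta')|&\le\lambda\big(|\alpha-\alpha'|+|\beta-\beta'|\big),\label{tv}\\
T_\lambda(\alpha,\beta')&\le2^p\big(T_\lambda(\alpha,\beta)+T_\lambda(\beta,\beta')\big).\label{tri}
\end{align}
For (\ref{tv}), leave added mass unmatched, and delete the part of a plan that uses removed mass. For (\ref{tri}), compose partial plans $\gamma,\gamma'$ through their disintegrations over $\beta$. The composite has mass at least $|\gamma|+|\gamma'|-|\beta|$.

If $\lambda$ is at least the $p$-th power of the diameter of the joint support, then an optimal plan has mass $\min(|\alpha|,|\beta|)$. In that range $T_\lambda$ depends on $\lambda$ only through the term $\lambda\big||\alpha|-|\beta|\big|$, and $T_\lambda=W$ when the masses are equal. Since $\sqrt N=o(\tau(N))$, the quantity $\og$ does not depend on $\lambda$. Moreover, (\ref{tv}) gives
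\begin{equation}\label{depois}
|\mc E_\lambda(N\mu)-\mc C_m(\mu,N)|\le2\lambda\sqrt N\qquad\text{if }\lambda\ge(\operatorname{diam}A)^p .
\end{equation}
Finally, for $p=1$ we have the Kantorovich--Rubinstein formula (see \cite{PR})
\begin{equation}\label{KR}
T_\lambda(\alpha,\beta)=\sup\Big\{\int f\,d(\alpha-\beta):\operatorname{Lip}f\le1,\ |f|\le\lambda\Big\}.
\end{equation}

\begin{lemma}\label{l1}
We have $\og(\nu+\nu')\le\og(\nu)+\og(\nu')$. If $\phi$ is $L$-Lipschitz on the support of $\nu$, then the image measure satisfies $\og(\phi_\#\nu)\le L^p\og(\nu)$ and $\ug(\phi_\#\nu)\le L^p\ug(\nu)$.
\end{lemma}

\begin{proof}
Superpose independent Poisson processes and use the subadditivity of $T_\lambda$. For the second statement, push plans forward to get $T_{L^p\lambda}(\phi_\#\alpha,\phi_\#\beta)\le L^pT_\lambda(\alpha,\beta)$.
\end{proof}

The next estimates are well known, but we need the inequalities that appear in their proof. For $1\le r<\infty$, with conjugate exponent $r'$, and a function $h$ on $\square$, put
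$$
\|h\|_{-1,r}:=\sup\Big\{\int_\square fh:\ \int_\square f=0,\ \|\nabla f\|_{r'}\le1\Big\}.
$$
This seminorm ignores the mean of $h$.

\begin{lemma}\label{l2}
Let $\nu$ be carried by a cube of side $\ell$ in $\RR^d$, with $|\nu|\ge2$, and let $\lambda=(\sqrt d\,\ell)^p$. Then $\mc E_\lambda(\nu)\le C\ell^p\tau(|\nu|)$. In the subcritical case the $L^2$ norm of $T_\lambda(\sX_\nu,\sY_\nu)$ obeys the same bound. Consequently,
\begin{align}
\og(\nu)&\le C\mc L_d(K)^a|\nu|^{1-a}&&\text{for $\nu$ on a compact set }K\subset\RR^d,\label{flatbd}\\
\og(\nu)&\le C_A|\nu|^{1-a}&&\text{for $\nu$ on a compact $d$-rectifiable set }A.\label{rectbd}
\end{align}
\end{lemma}

\begin{proof}
We may assume that the cube is $\square$. Write $\sX,\sY$ for $\sX_\nu,\sY_\nu$, and put $\xi:=\sX-\sY$ and $\lambda_0:=d^{p/2}$. The values of $\xi$ on disjoint sets $Q$ are independent and centered, with variances $m\nu(Q)$.

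In the subcritical case, let $\mc D_k$ be the partition of $\square$ into dyadic cubes of side $2^{-k}$. Match as much mass as possible inside each cube of $\mc D_n$. Then match as much of the remainder as possible inside each cube of $\mc D_{n-1}$, and so on. The mass left in a cube $Q$ is $|\xi(Q)|$. Hence
\begin{equation}\label{dyadic}
T_{\lambda_0}(\sX,\sY)\le\sum_{Q\in\mc D_n}T_{\lambda_02^{-np}}(\sX|_Q,\sY|_Q)+\Sigma_n,
\end{equation}
where $\Sigma_n:=C\sum_{k\le n}2^{-kp}\sum_{Q\in\mc D_k}|\xi(Q)|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{sigma}
\|\Sigma_n\|_{L^2}\le C|\nu|^{1/2}2^{n(d/2-p)} .
\end{equation}
The first sum in (\ref{dyadic}) is at most $\lambda_02^{-np}(|\sX|+|\sY|)$. Now choose $2^{nd}$ comparable to $|\nu|$.

In the critical case, every bounded probability density $\varrho$ on $\square$ satisfies
\begin{equation}\label{log}
\|\varrho\|_{-1,2}^2\le C\log(2+\|\varrho\|_\infty).
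\end{equation}
Indeed, the left side is $\sum_{k\ne0}\hat\varrho_k^2/(\pi|k|)^2$, where the coefficients in the orthonormal cosine basis satisfy $|\hat\varrho_k|\le2$ and $\sum\hat\varrho_k^2\le\|\varrho\|_\infty$. Split the sum at $|k|^2=\|\varrho\|_\infty$.

Divide $\square$ into $n^2$ equal squares $I$, with $n=\lceil|\nu|^{1/2}\rceil$. By (\ref{KR}),
$$
T_{\lambda_0}(\sX,\sY)\le\frac{\sqrt2}n(|\sX|+|\sY|)+\lambda_0|\xi(\square)|+\Big\|\sum_I\xi(I)\,n^2\one_I\Big\|_{-1,2}.
$$
By independence and (\ref{log}), the last term has second moment at most $C|\nu|\log n$.

To get (\ref{flatbd}), cover $K$ by finitely many cubes of total volume close to $\mc L_d(K)$, and apply Lemma \ref{l1} and H\"older's inequality. For (\ref{rectbd}), write $A=\phi(K)$ with $K\subset\RR^d$ compact and $\phi$ Lipschitz. The map $\phi|_K$ has a Borel right inverse, so $\nu=\phi_\#\tilde\nu$ for a measure $\tilde\nu$ on $K$. Apply Lemma \ref{l1} and (\ref{flatbd}).
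\end{proof}

The truncated cost satisfies the inequality opposite to that of Lemma \ref{l1}.

\begin{lemma}\label{l3}
Consider finite measures on a fixed compact $d$-rectifiable set.

{\rm(a)} Each $\ug_\Lambda$ is continuous in total variation. In the critical case so is $\og$.

{\rm(b)} If $\nu$ and $\nu'$ are mutually singular, then $\ug_\Lambda(\nu+\nu')\ge\ug_\Lambda(\nu)+\ug_\Lambda(\nu')$. The same inequality holds for $\ug$.
\end{lemma}

\begin{proof}
Couple the processes for $\nu$ and $\nu'$ so that they share the part with intensity $\min(\nu,\nu')$. By (\ref{tv}),
\begin{equation}\label{Etv}
|\mc E_\lambda(\nu)-\mc E_\lambda(\nu')|\le2\lambda|\nu-\nu'|.
\end{equation}
In the subcritical case this shows that $\ug_\Lambda$ is $2\Lambda$-Lipschitz. In the critical case (\ref{KR}) is a seminorm of $\alpha-\beta$. So the left side of (\ref{Etv}) is at most $\mc E_\lambda((\nu-\nu')_+)+\mc E_\lambda((\nu'-\nu)_+)$, and (\ref{rectbd}) gives (a).

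By (a) and inner regularity, it suffices to prove (b) for measures with disjoint compact supports. Since $\lambda_N\to0$, the cost $T_{\Lambda\lambda_N}$ is then exactly additive for large $N$. Letting $\Lambda\uparrow\infty$ gives the statement for $\ug$.
\end{proof}

\subsection{Lemmas from geometric measure theory.}

The first of these is the decomposition used in \cite{BHS}.

\begin{lemma}[{\cite[3.2.18]{Fed}}]\label{l4}
Let $A$ be a compact $d$-rectifiable set and $\eps>0$. There are compact sets $K_i\subset\RR^d$ and maps $\psi_i:K_i\to A$, $i=1,2,\dots$, such that $\psi_i$ and $\psi_i^{-1}$ are $(1+\eps)$-Lipschitz and the sets $\psi_i(K_i)$ are disjoint and cover $\mc H_d$-almost all of $A$.
\end{lemma}

The second describes the preimage of a null set.

\begin{lemma}\label{l5}
Let $\phi:\RR^d\to\RR^{d'}$ be $L$-Lipschitz, let $Z$ be a Borel set with $\mc H_d(Z)=0$, and let $0<\eps<1$. Up to a Lebesgue null set, $\phi^{-1}(Z)$ is a countable disjoint union of Borel sets $G_i$ with the following property. There is a linear map $S_i$ of $\RR^d$ with determinant $\eps$ such that
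$$|\phi(x)-\phi(y)|\le3L|S_i(x-y)|,\qquad x,y\in G_i.$$
\end{lemma}

\begin{proof}
By Rademacher's theorem and the area formula, $D\phi(x)$ exists and has a nontrivial kernel at almost every $x\in\phi^{-1}(Z)$. For such $x$, a fixed finite $\eps$-net of the unit sphere contains a vector $e$ with $|D\phi(x)e|\le L\eps$. Let $S$ multiply $e$ by $\eps$ and fix $e^\perp$. Then $|D\phi(x)v|\le2L|Sv|$ for all $v$. Hence there is an integer $k$ such that $|\phi(y)-\phi(x)|\le3L|S(y-x)|$ whenever $|y-x|\le1/k$. Sort the points $x$ according to $(e,k)$, and cut each class into pieces of diameter at most $1/k$.
\end{proof}

\subsection{Regularity lemma.}

In \cite{BHS} the exceptional part of the set is controlled through its Minkowski content. In our critical case, covering numbers alone would lose a factor $\sqrt{\log N}$. We therefore work with the parametrization.

\begin{lemma}\label{l6}
If $\nu$ is a finite measure on a compact $d$-rectifiable set $A$ and is singular with respect to $\mc H_d$, then $\og(\nu)=0$.
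\end{lemma}

\begin{proof}
Write $A=\phi(K)$ and $\nu=\phi_\#\tilde\nu$ as in the proof of Lemma \ref{l2}, and extend $\phi$ to an $L$-Lipschitz map on $\RR^d$. Let $Z$ be an $\mc H_d$-null Borel set carrying $\nu$, and apply Lemma \ref{l5}. Choose disjoint compact subsets $K_0,\dots,K_k$ of $K$ that carry all but $\eps$ of the mass of $\tilde\nu$, with $\mc L_d(K_0)=0$ and $K_i\subset G_i$ for $i\ge1$.

By (\ref{flatbd}), the part of $\tilde\nu$ on $K_0$ contributes nothing. For $i\ge1$, the map $\phi|_{K_i}$ is $S_i$ followed by a $3L$-Lipschitz map. So Lemmas \ref{l1} and \ref{l2} give
\begin{align*}
\og(\nu)&\le C_A\eps^{1-a}+CL^p\sum_{i=1}^k\big(\eps\mc L_d(K_i)\big)^a\tilde\nu(K_i)^{1-a}\\
&\le C_A\eps^{1-a}+CL^p\big(\eps\mc L_d(K)\big)^a|\nu|^{1-a}.
\end{align*}
Let $\eps\to0$.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}.}

In this section we assume Theorem \ref{th3} and write $C_*:=C_{p,d,m}$. We first treat densities in $\RR^d$. The subcritical upper bound in the next lemma follows \cite{BB,DSS}.

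\begin{lemma}\label{l7}
If $\rho\ge0$ is integrable and has bounded support in $\RR^d$, then
$$\ug(\rho\mc L_d)=\og(\rho\mc L_d)=C_*\int\rho^{1-a}.$$
\end{lemma}

\begin{proof}
By scaling we may assume that $\rho$ is supported in $\square$. Let $\rho_n$ be obtained by averaging $\rho$ over the cubes of $\mc D_n$. Then $\rho_n\to\rho$ in $L^1$ and almost everywhere, and $\int\rho_n^{1-a}\to\int\rho^{1-a}$.

Put $b(\Lambda):=\ug_\Lambda(\mc L^\square)$. This function is nondecreasing and tends to $C_*$; in the critical case it is constant. For a cube $Q$ and a number $t>0$, scaling gives
$$
\ug_\Lambda(t\mc L_d|_Q)=t^{1-a}\mc L_d(Q)\,b(\Lambda t^a),\qquad
\og(t\mc L_d|_Q)=C_*t^{1-a}\mc L_d(Q).
$$
By Lemma \ref{l3} and Fatou's lemma,
$$
\ug_\Lambda(\rho\mc L_d)=\lim_n\ug_\Lambda(\rho_n\mc L_d)\ge\liminf_n\int\rho_n^{1-a}\,b(\Lambda\rho_n^a)\ge\int\rho^{1-a}\,b(\Lambda\rho^a/2).
$$
Letting $\Lambda\to\infty$ gives the lower bound.

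In the critical case the upper bound follows from Lemmas \ref{l1} and \ref{l3}(a), applied to $\rho_n$. In the subcritical case put $h(s):=\mc E_{\lambda_0}(s\mc L^\square)$, with $\lambda_0=d^{p/2}$. For every $\eps>0$ we have $h(s)\le(C_*+\eps)s^{1-a}+C_\eps$ for all $s\ge0$.

Fix $R\ge1$. For large $N$ choose $n$ so that $\ell:=2^{-n}$ satisfies $R\le\ell N^{1/d}<2R$. Apply (\ref{dyadic}) and (\ref{sigma}) to $N\rho\mc L_d$, and use (\ref{Etv}) to replace $\rho$ by $\rho_n$ in each cube of $\mc D_n$. We get
\begin{multline*}
\frac{\mc E_{\lambda_0}(N\rho\mc L_d)}{N^{1-a}}\le(C_*+\eps)\int\rho_n^{1-a}+C_\eps R^{p-d}\\
+CR^p\|\rho-\rho_n\|_1+C\|\rho\|_1^{1/2}R^{p-d/2}.
\end{multline*}
Let $N\to\infty$, then $R\to\infty$, and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
By (\ref{depois}), every limit point of $\mc C_m(\mu,N)/\tau(N)$ lies between $\ug(\mu)$ and $\og(\mu)$. Fix $\eps>0$ and take $K_i,\psi_i$ from Lemma \ref{l4}. Put
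$$A_i:=\psi_i(K_i),\qquad \mu_i:=\rho\,\mc H_d|_{A_i},\qquad I_i:=\int_{A_i}\rho^{1-a}\,d\mc H_d.$$
Then $\sum_iI_i=\int_A\rho^{1-a}\,d\mc H_d$, which is finite because $\mc H_d(A)<\infty$.

The measure $(\psi_i^{-1})_\#\mu_i$ has Lebesgue density $(\rho\circ\psi_i)J_i$, where $(1+\eps)^{-d}\le J_i\le(1+\eps)^d$. Lemmas \ref{l1} and \ref{l7} therefore give
$$
(1+\eps)^{-2p}C_*I_i\le\ug(\mu_i)\le\og(\mu_i)\le(1+\eps)^{2p}C_*I_i .
$$
For each $k$, the measures $\mu_1,\dots,\mu_k$ and $\mu-\sum_{i\le k}\mu_i$ are mutually singular. By Lemma \ref{l3}(b),
$$\ug(\mu)\ge(1+\eps)^{-2p}C_*\sum_{i\le k}I_i .$$
On the other hand, $\mu=\sum_i\mu_i+\mu_s$. By Lemma \ref{l1}, Lemma \ref{l6} and (\ref{rectbd}),
$$
\og(\mu)\le(1+\eps)^{2p}C_*\sum_{i\le k}I_i+C_A\Big(\sum_{i>k}|\mu_i|\Big)^{1-a}.
$$
Let $k\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Proof of Theorem \ref{th3}(a).}

Let $\sX,\sY$ be the random measures associated with Lebesgue measure on all of $\RR^d$, and let $\sX_R,\sY_R$ be their restrictions to $Q_R:=[0,R)^d$. By scaling,
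$$
g_*:=\ug(\mc L^\square)=\sup_\Lambda\liminf_{R\to\infty}R^{-d}\,\EE\,T_\Lambda(\sX_R,\sY_R).
$$
This number is finite by Lemma \ref{l2}. It is positive because, on average, a fixed fraction of the mass of $\sY$ lies at distance more than $1$ from all points of $\sX$.

Write $T:=T_\lambda$ with $\lambda:=(\sqrt dR)^p$. We must prove that
\begin{equation}\label{goal}
\limsup_{R\to\infty}R^{-d}\,\EE\,T(\sX_R,\sY_R)\le g_* .
\end{equation}
It suffices to consider integers $R$. Indeed, the function $h$ of Section 4 is subadditive and satisfies $h(s)\le C(1+s^{1-a})$.

We first pass to a stationary coupling of $\sX$ and $\sY$; such couplings are studied in \cite{HS}. We then cut it off near the boundary of a large cube, in the manner familiar from stochastic homogenization (compare \cite{HGT}).

\begin{lemma}\label{l8}
There is a random measure $\gamma$ on $\RR^d\times\RR^d$ with marginals $\sX$ and $\sY$ and with the following properties. It is a measurable function of $(\sX,\sY)$. The law of $(\sX,\sY,\gamma)$ is invariant under translations of $\RR^d$ and under $x\mapsto-x$. Finally,
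$$\EE\int\one_{Q_1}(x)|x-y|^p\,d\gamma\le g_* .$$
\end{lemma}

We use freely the mass transport principle: for a stationary $\gamma$ and $F\ge0$, the mean of $\int\one_{Q_1}(x)F(x-y)\,d\gamma$ is unchanged when $\one_{Q_1}(x)$ is replaced by $\one_{Q_1}(y)$.

\begin{proof}
For each integer $k\ge1$ choose $R_k$ with $R_k^{-d}\,\EE\,T_k(\sX_{R_k},\sY_{R_k})\le g_*+1/k$. Tile $\RR^d$ by cubes of side $R_k$, shifted by an independent uniform vector. In every tile select an optimal partial plan for $T_k$, by one fixed measurable rule. Then reflect the whole picture with probability $1/2$.

This gives a triple $(\sX,\sY,\gamma_k)$ with the required invariance. Per unit volume, the expected transport cost of $\gamma_k$ is at most $g_*+1/k$, and the expected unmatched mass is at most $(g_*+1)/k$.

The marginals of $\gamma_k$ are dominated by $\sX$ and $\sY$. So the triples are tight in the vague topology, and the masses that $\gamma_k$ gives to a bounded set are uniformly integrable. Let $(\sX,\sY,\gamma')$ be a subsequential limit in law. It is invariant, its marginals are dominated by $\sX$ and $\sY$, and its cost per unit volume is at most $g_*$ by lower semicontinuity.

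Under $\gamma_k$, pairs with $|x-y|>r$ have expected mass at most $(g_*+1)r^{-p}$ per unit volume. Hence both marginals of $\gamma'$ have intensity $1$, and so they equal $\sX$ and $\sY$ almost surely. Now take $\gamma:=\EE[\gamma'\mid\sX,\sY]$.
\end{proof}

Fix $\eps\in(0,1)$ and a smooth function $\chi_0$ with $0\le\chi_0\le1$, compactly supported in the interior of $\square$, such that $\int_\square(1-\chi_0)\le\eps$. Put $\chi(x):=\chi_0(x/R)$ and
$$\gamma_\chi:=\min(\chi(x),\chi(y))\,\gamma.$$
Let $e_1$ be the first marginal of $(\chi(x)-\chi(y))_+\gamma$, and let $e_2$ be the second marginal of $(\chi(y)-\chi(x))_+\gamma$. The marginals of $\gamma_\chi$ are $\chi\sX-e_1$ and $\chi\sY-e_2$. With $e_i':=(1-\eps)e_i$, subadditivity gives
\begin{multline}\label{split}
T(\sX_R,\sY_R)\le\int|x-y|^p\,d\gamma_\chi+T\big((1-\chi)\sX_R,(1-\chi)\sY_R\big)\\
+T(\eps\sX_R+e_1',\,\eps\sY_R+e_2').
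\end{multline}

The first term has mean at most $g_*R^d$. For the second, keep each Poisson point $x$ independently with probability $1-\chi(x)$. By Jensen's inequality and Lemma \ref{l2}, for large $R$ its mean is at most
$$\mc E_\lambda\big((1-\chi)\mc L_d|_{Q_R}\big)\le C\eps^{1-a}R^d.$$
It remains to estimate the third term. From here on, constants $C'$ may depend on $\chi_0$.

\medskip
{\em The case $p<1$.} The third term is at most $\eps T(\sX_R,\sY_R)+\lambda(|e_1|+|e_2|)$, and
$$
\lambda\,\EE(|e_1|+|e_2|)\le C'R^d\,\EE\int\one_{Q_1}(x)\,R^p\min(|x-y|/R,1)\,d\gamma .
$$
The integrand is at most $|x-y|^p$ and tends to zero. So the right side is $o(R^d)$, and (\ref{goal}) follows on letting $\eps\to0$.

\medskip
{\em The case $p\ge1$.} For $z\in\ZZ^d$ put
$$
S_z:=\int\big(\one_{z+Q_1}(x)+\one_{z+Q_1}(y)\big)|x-y|\,d\gamma,\qquad
D_z:=\int\one_{z+Q_1}(y)\,(x-y)\,d\gamma .
$$
Take $q=1$ if $p=1$. Otherwise take $q\in(1,p)$ with $1/q<1/p+1/d$. Poisson variables have all moments, so H\"older's inequality gives $\EE S_0^q<\infty$.

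The family $(D_z)$ is stationary. It is ergodic because $\gamma$ is a function of $(\sX,\sY)$, and $\EE D_0=0$ by the reflection symmetry. The mean ergodic theorem gives, for every continuous vector field $F$ with compact support,
\begin{equation}\label{erg}
R^{-d}\sum_zF(z/R)\cdot D_z\to0\quad\text{in }L^1 .
\end{equation}

Let $\bar e_i$ be the density obtained by spreading the mass $e_i(z+Q_1)$ uniformly over each unit cube. It is at most $C'S_z/R$ on $z+Q_1$. Define $h_R(v):=R(\bar e_1-\bar e_2)(Rv)$ for $v\in\square$. Then $\EE\|h_R\|_q^q$ is bounded in $R$. We claim that
\begin{equation}\label{weak}
\|h_R\|_{-1,p}\to0\quad\text{in probability}.
\end{equation}

Let $\zeta$ be smooth with compact support in $\RR^d$. Up to an error of mean $O(1/R)$, the integral $\int\zeta h_R$ equals
$$
R^{1-d}\int\Big[\zeta\Big(\frac xR\Big)(\chi(x)-\chi(y))_+-\zeta\Big(\frac yR\Big)(\chi(y)-\chi(x))_+\Big]\,d\gamma .
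$$
The bracket, multiplied by $R$, differs from $(\zeta\nabla\chi_0)(y/R)\cdot(x-y)$ by at most a constant times $|x-y|\min(|x-y|/R,1)$. The difference vanishes unless $x$ or $y$ lies in $Q_R$. By dominated convergence its contribution tends to zero in $L^1$. Replacing $y/R$ by $z/R$ on $z+Q_1$ makes a further error of mean $O(1/R)$. Thus (\ref{erg}) shows that $\int\zeta h_R\to0$ in $L^1$.

The functions $f$ in the definition of $\|\cdot\|_{-1,p}$ form a precompact set in $L^{q'}$. This is Rellich's theorem, or the Arzel\`a--Ascoli theorem if $p=1$. So for each $\eta>0$ there are finitely many smooth $\zeta_i$ with
$$\|h_R\|_{-1,p}\le\eta\|h_R\|_q+\max_i\Big|\int\zeta_ih_R\Big|.$$
This proves (\ref{weak}).

We now use the reserved fraction $\eps$ of the mass to transport the leftovers. Let $w_i:=\eps+(1-\eps)\bar e_i$ on $Q_R$, and identify these densities with measures. By (\ref{tri}), the third term of (\ref{split}) is at most
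$$
C\big[T(\eps\sX_R+e_1',w_1)+T(w_1,w_2)+T(w_2,\eps\sY_R+e_2')\big].
$$
The first summand is at most $\eps T(\sX_R,\mc L_d|_{Q_R})+C|e_1|$. By Lemma \ref{l2} with $m=1$, its mean is at most $C\eps R^d+O(R^{d-1})$. The last summand is bounded in the same way.

For the middle summand, add a constant to the lighter of $w_1,w_2$ so that the masses agree. Since $|e_1|-|e_2|=\int\chi\,d(\sX-\sY)$, the expected cost of doing so is $O(R^{p+d/2})=o(R^d)$, by (\ref{tv}).

Two densities on a cube that have equal mass and are at least $\eps$ satisfy $W\le\eps^{1-p}\int|j|^p$, for every field $j$ with zero normal component whose divergence is their difference. This is the Benamou--Brenier bound applied to the linear interpolation; see \cite[Theorem 8.3.1]{AGS}. By duality and scaling, the remaining cost is therefore at most $\eps^{1-p}R^d\|h_R\|_{-1,p}^p$. For $p=1$ this is just Kantorovich--Rubinstein duality.

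Altogether, $R^{-d}T(\sX_R,\sY_R)\le U_R+V_R$ with $U_R,V_R\ge0$, where $V_R\to0$ in probability and
$$\limsup_R\EE U_R\le g_*+C\eps^{1-a}.$$
The left side is bounded in $L^2$ by Lemma \ref{l2}. Hence its minimum with $V_R$ tends to zero in $L^1$. Letting $\eps\to0$ proves (\ref{goal}).\qed

\section{Proof of Theorem \ref{th3}(b).}

Here $p=1$ and $d=2$. We apply the subdivision at every scale. In each square we freeze a matrix-valued weight, determined by the coarser scales, and solve a quadratic problem with that weight. The upper bound builds a flux. The lower bound builds a Lipschitz test function, with a stopping rule of the kind introduced in \cite{AKT}.

\subsection{The function $u$.}

Equation (\ref{ode}) can be written as
$$y'(s)=-\tfrac12\Big(\int_0^1y(\theta s)^{-2}\,d\theta\Big)^{1/2}.$$
Picard iteration gives a unique smooth solution, which continues as long as $y>0$. Since $y'\le-1/2$, it reaches zero at some $s_0\le2$.

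Put $u(P):=s_0^{-1/2}y(s_0|P|^2)$ for $|P|\le1$. This function is smooth in the open disc, and $u(0)=\kappa$. As a function of $r=|P|$ it satisfies $u'<0$ and $u'u''=r/u^2$ for $r>0$. Hence $-D^2u$ is positive definite and $\det D^2u=u^{-2}$.

Moreover, $(|u'|^3)'=3r(1/u)'$. So $|u'|\to\infty$ as $r\to1$, while $|u'|^3\le3/u$. It follows that $-\nabla u$ is a diffeomorphism of the open disc onto $\RR^2$. It also follows that the eigenvalues $r/|u'|$ and $|u'|u^2/r$ of $(-D^2u)^{-1}$ tend to zero as $r\to1$.

For $t>0$ define
$$
\Psi(t,P):=\sqrt t\,u(P),\qquad V(t,j):=\max_{|P|\le1}\big(P\cdot j+\Psi(t,P)\big).
$$
Then $V(t,j)\ge|j|$ and $V(t,0)=\sqrt t\,\kappa$. At the maximizing $P$ we have $D^2V=(-D^2\Psi)^{-1}$ and $\partial_tV=\partial_t\Psi=u/(2\sqrt t)$. Therefore
\begin{equation}\label{pde}
\partial_t\Psi=\frac1{2\sqrt{\det D^2\Psi}},\qquad\partial_tV=\frac12\sqrt{\det D^2V}.
\end{equation}
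On $[\eps,2]\times\RR^2$, for any $\eps>0$, the functions $\partial_tV$ and $D^2V$ are continuous and vanish at infinity. So they are bounded and uniformly continuous there.

\subsection{One step of the subdivision.}

Divide $\square$ into $M^2$ equal {\em cells} $I$. Put $h_I:=M^2\one_I-1$ and $L:=(\log M)/(2\pi)$.

\begin{lemma}\label{l9}
Let $\mc K$ be a compact set of positive definite $2\times2$ matrices and let $\eta>0$. For some $M\ge2$ one can assign to each $B\in\mc K$ vector fields $J_I$ and functions $F_I$ on $\square$ with the following properties. The assignment is measurable and takes finitely many values. Each $J_I$ is Lipschitz on every cell and satisfies $\int J_I\cdot\nabla f=\int fh_I$ for all Lipschitz $f$. Each $F_I$ is smooth and compactly supported in the interior of $\square$. Finally,
\begin{align}
M^{-2}\sum_I\int J_I\cdot BJ_I&\le\big(\sqrt{\det B}+\eta\big)L,\label{cellJ}\\
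M^{-2}\sum_I\int\Big(F_Ih_I-\frac12\nabla F_I\cdot B\nabla F_I\Big)&\ge\Big(\frac1{2\sqrt{\det B}}-\eta\Big)L.\label{cellF}
\end{align}
\end{lemma}

\begin{proof}
Constants here depend on $\mc K$. Put $r:=1/\log M$. Call a cell {\em inner} if its distance from $\partial\square$ is at least $Cr$, for a suitably large $C$. The other cells form a fraction $O(r)$ of the total. For them take $F_I=0$, and use (\ref{log}) to find $J_I$ with $\int|J_I|^2\le C\log M$.

For an inner cell, place the origin at its center. With $w:=x\cdot Bx$, consider the field
$$
\frac{\sqrt{\det B}}{2\pi}\,\frac xw\,\big[\min(1,M^2w)-\min(1,w/r^2)\big].
$$
Its divergence is the difference of the uniform probability densities on the ellipses $\{w\le M^{-2}\}$ and $\{w\le r^2\}$. Its energy $\int J\cdot BJ$ is at most $\sqrt{\det B}\,L+C$.

By the Poincar\'e inequality, the first density is within $C$ of $M^2\one_I$ in the seminorm $\|\cdot\|_{-1,2}$. By (\ref{log}), the second has seminorm at most $C\sqrt{\log\log M}$. Adding the two corresponding correcting fields, and choosing signs, we obtain $J_I\in L^2$ with the required divergence and with energy at most $\sqrt{\det B}\,L+o(L)$.

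There is a solution $J^0_I$ of the same divergence equation that is affine on each cell. To find it, integrate $h_I$ minus its row averages in $x_1$, and integrate the row averages in $x_2$. The difference $J_I-J^0_I$ is orthogonal to all gradients. So it is an $L^2$ limit of rotated gradients of smooth compactly supported functions. We may therefore take $J_I$ to be Lipschitz on every cell.

Next let $|x|_B:=(x\cdot B^{-1}x)^{1/2}$, and choose $C_1$ so that $|x|_B\le C_1/M$ on $I$. The function
$$
F:=\frac1{2\pi\sqrt{\det B}}\min\Big(\log_+\frac r{|x|_B},\ \log\frac{rM}{C_1}\Big)
$$
equals $\log(rM/C_1)/(2\pi\sqrt{\det B})$ on $I$. The integral $\int\nabla F\cdot B\nabla F$ has the same value, and $\int F\le C$. Let $F_I$ be a close smooth approximation of $F$.

For large $M$ this gives (\ref{cellJ}) and (\ref{cellF}) with $\eta/2$ in place of $\eta$, for all $B\in\mc K$. Each choice then works with $\eta$ on a neighborhood of $B$, and compactness completes the proof.
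\end{proof}

Given $M$, let $\sX,\sY$ correspond to the intensity $N\mc L^\square$. Put $\xi:=\sX-\sY$, and define $n$ by $M^{2n}\le N<M^{2n+2}$. We normalize by
$$
\Theta:=\sqrt{mNnL}\sim\sqrt{\frac m{4\pi}}\,\sqrt{N\log N}.
$$

The squares of {\em level} $k$ are those of the grid with side $M^{-k}$. Let $\mc F_k$ be generated by the masses that $\sX$ and $\sY$ give to these squares. Then $\xi_k:=\EE[\xi\mid\mc F_k]$ is the average of $\xi$ over the squares of level $k$.

Let $Q$ be a square of level $k<n$. Let $x_Q$ be its center, let $\iota_Q:Q\to\square$ be the natural similarity, and put $Q_I:=\iota_Q^{-1}(I)$. Define
$$
Z_I:=\frac{\xi(Q_I)-M^{-2}\xi(Q)}{\sqrt{mN}\,M^{-k-1}},
$$
so that $\sum_IZ_I=0$ and
\begin{equation}\label{incr}
\xi_{k+1}-\xi_k=\sqrt{mN}\,M^{k+1}Z_I\quad\text{on }Q_I .
\end{equation}
Given $\mc F_k$, the numbers of Poisson points in the $Q_I$ are multinomial. Thus the $Z_I$ are conditionally exchangeable and centered, and
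\begin{equation}\label{cov}
\EE[Z_IZ_{I'}\mid\mc F_k]=s_Q\,(\delta_{II'}-M^{-2}).
\end{equation}
Here $s_Q$ is the number of Poisson points in $Q$ divided by its mean, so $\EE|s_Q-1|\le M^{k-n}$. Since $NM^{-2k-2}\ge1$, we also have $\EE Z_I^4\le C$.

Below, $\eps$ and $\eta$ are fixed small positive numbers. Constants $C$ may depend on $\eps$, $\eta$ and $M$, but not on $N$ or $k$. Constants $C_\eps$ depend only on $\eps$.

\subsection{The upper bound.}

Apply Lemma \ref{l9} to a compact set containing all the matrices $D^2V(t,j)+\eta\,\mathrm{Id}$ with $t\in[\eps,2]$. Put $t_k:=1+\eps-k/n$.

We define $\mc F_k$-measurable vector fields $S_k$ recursively, starting from $S_0:=0$. On a square $Q$ of level $k$ let $B_Q:=D^2V(t_k,S_k(x_Q))$. Take the fields $J_I$ assigned to $B_Q+\eta\,\mathrm{Id}$, and put
$$
\Delta_k:=\frac1{M\sqrt{nL}}\sum_IZ_I\,J_I\circ\iota_Q\quad\text{on }Q,\qquad S_{k+1}:=S_k+\Delta_k .
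$$
By (\ref{incr}), $\Theta\int S_n\cdot\nabla f=\int f(\xi_n-\xi_0)$ for every Lipschitz $f$. If $f$ is $1$-Lipschitz, then $\int f\,d(\xi-\xi_n)\le\sqrt2M^{-n}(|\sX|+|\sY|)$. So (\ref{KR}) gives
\begin{equation}\label{up1}
\mc E_{\sqrt2}(N\mc L^\square)\le\Theta\,\EE\int_\square|S_n|+C\sqrt N\le\Theta\,\EE\int_\square V(t_n,S_n)+C\sqrt N .
\end{equation}

On each square of level $i+1$, the field $\Delta_i$ has Lipschitz constant at most $Cn^{-1/2}M^i\max_I|Z_I|$. Summing over $i<k$, we see that for $x\in Q$ the random vectors $S_k(x)-S_k(x_Q)$ and $\Delta_k(x)$ have $L^4$ norms at most $Cn^{-1/2}$. Taylor's formula gives, at the point $x$,
\begin{multline*}
V(t_{k+1},S_{k+1})-V(t_k,S_k)=\nabla V(t_k,S_k)\cdot\Delta_k+\frac12\Delta_k\cdot B_Q\Delta_k\\
-\frac1n\partial_tV(t_k,S_k(x_Q))+\mathrm{err},
\end{multline*}
where
$$
|\mathrm{err}|\le\omega\big(|S_k(x)-S_k(x_Q)|+|\Delta_k|+1/n\big)\big(|\Delta_k|^2+1/n\big)
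$$
and $\omega$ is a bounded modulus of continuity. By the Cauchy--Schwarz inequality, $\EE|\mathrm{err}|=o(1/n)$ uniformly in $k$ and $x$.

The first term on the right has conditional mean zero given $\mc F_k$. By (\ref{cov}) and (\ref{cellJ}), the average of the second term over $Q$ has conditional mean at most
$$\frac{s_Q}{2n}\big(\sqrt{\det B_Q}+C_\eps\sqrt\eta\big).$$
By (\ref{pde}), the third term equals $-\sqrt{\det B_Q}/(2n)$. Summing over $Q$ and $k$, and using $\EE|s_Q-1|\le M^{k-n}$, we obtain
$$
\EE\int_\square V(t_n,S_n)\le\sqrt{1+\eps}\,\kappa+C_\eps\sqrt\eta+o(1).
$$
Insert this into (\ref{up1}), and let $N\to\infty$, $\eta\to0$ and $\eps\to0$, in this order. We get $\og(\mc L^\square)\le\kappa\sqrt{m/(4\pi)}$.

\subsection{The lower bound.}

Apply Lemma \ref{l9} to the set of matrices $-D^2\Psi(t,P)$ with $\eps\le t\le1$ and $|P|\le1-\eps$. Now put $t_k:=1-k/n$ and $n':=\lfloor(1-\eps)n\rfloor$.

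We define functions $f_k$, $0\le k<n'$, recursively, and we write $P_k:=\sum_{i<k}\nabla f_i$. The square $\square$ is declared {\em active}. A square $Q$ of level $k\ge1$ is active if its parent is active and $|P_k(x_Q)|\le1-\eps$. On inactive squares of level $k$ let $f_k:=0$. On an active square $Q$ of level $k$, take the functions $F_I$ assigned to $B_Q:=-D^2\Psi(t_k,P_k(x_Q))$, and put
$$
f_k:=\frac{M^{-k}}{M\sqrt{nL}}\sum_I\widetilde Z_I\,F_I\circ\iota_Q,\qquad
\widetilde Z_I:=Z_I\,\one\big\{\max_{I'}|Z_{I'}|\le n^{1/4}\big\}.
$$
The $\widetilde Z_I$ are conditionally exchangeable and sum to zero, so $\EE[f_k\mid\mc F_k]=0$. The fourth moment bound gives
\begin{equation}\label{trunc}
\EE|\widetilde Z_I\widetilde Z_{I'}-Z_IZ_{I'}|\le Cn^{-1/2}.
\end{equation}
Note also that $\widetilde Z_IZ_{I'}=\widetilde Z_I\widetilde Z_{I'}$.

Each $f_k$ is smooth, and its derivatives of order $l\le2$ are bounded by $Cn^{-1/4}M^{k(l-1)}$. Hence $P_k$ oscillates by at most $Cn^{-1/4}$ on each square of level $k$. For large $N$ it follows that $|P_k|\le1-\eps/2$ everywhere, for all $k\le n'$. It also follows that $|P_k|\ge1-2\eps$ on every inactive square of level $k$ whose parent is active.

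Thus $f:=\sum_kf_k$ is $1$-Lipschitz. For any fixed $\Lambda$ and large $N$ we have $|f|\le Cn^{-1/4}\le\Lambda\lambda_N$. The function $f_k$ is $\mc F_{k+1}$-measurable and conditionally centered given $\mc F_k$. So (\ref{KR}) yields
\begin{equation}\label{low1}
\mc E_{\Lambda\lambda_N}(N\mc L^\square)\ge\EE\int f\,d\xi=\Theta\sum_{k<n'}\EE\int_\square G_k,
\end{equation}
where $G_k:=\Theta^{-1}f_k\,(\xi_{k+1}-\xi_k)$.

Let $Q$ be an active square of level $k$. By (\ref{incr}), the average of $G_k$ over $Q$ is
$$\frac1{nL}\sum_{I,I'}\widetilde Z_IZ_{I'}\int_{I'}F_I .$$
By (\ref{cov}), (\ref{trunc}) and (\ref{cellF}), the average over $Q$ of $G_k-\frac12\nabla f_k\cdot B_Q\nabla f_k$ has conditional mean at least
$$
\frac{s_Q}n\Big(\frac1{2\sqrt{\det B_Q}}-\eta\Big),
$$
up to an error of mean $O(n^{-3/2})$. On the other hand, Taylor's formula and (\ref{pde}) give, on $Q$,
\begin{multline*}
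\Psi(t_{k+1},P_{k+1})-\Psi(t_k,P_k)=\nabla\Psi(t_k,P_k)\cdot\nabla f_k-\frac12\nabla f_k\cdot B_Q\nabla f_k\\
-\frac1{2n\sqrt{\det B_Q}}+O\big(n^{-1/4}(|\nabla f_k|^2+1/n)\big).
\end{multline*}
The first term on the right has conditional mean zero, and $\EE|\nabla f_k|^2\le C/n$.

For $x\in\square$ let $k(x)$ be the first level at which the square containing $x$ is inactive. Put $k(x):=n'$ if there is no such level below $n'$. Add the last two estimates and sum over all active squares of levels below $n'$. The increments of $\Psi$ telescope, and we find
$$
\sum_{k<n'}\EE\int_\square G_k+\EE\int_\square\Psi\big(t_{k(x)},P_{k(x)}(x)\big)\,dx\ge\Psi(1,0)-\eta-o(1).
$$

At every $x$, either $|P_{k(x)}(x)|\ge1-2\eps$ or $t_{k(x)}\le2\eps$. So the second integrand is at most
$$\max\Big(\sup_{|P|\ge1-2\eps}u(P),\ \sqrt{2\eps}\,\kappa\Big),$$
which tends to zero with $\eps$. Since $\Psi(1,0)=\kappa$, inequality (\ref{low1}) gives $\ug_\Lambda(\mc L^\square)\ge\kappa\sqrt{m/(4\pi)}$. This completes the proof of Theorem \ref{th3}, and with it the proofs of Theorems \ref{th1} and \ref{th2}.\qed

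\end{document}
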